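\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\calD}{\mathcal D}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\PP}{\mathsf P}
\newcommand{\KK}{\mathsf K}
\newcommand{\mm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{def*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hard wall universality at every temperature]{Hard wall universality for two-dimensional Coulomb gases at every temperature}
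\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a two-dimensional Coulomb gas at an arbitrary inverse temperature $\beta>0$, pressed against an analytic hard wall. Without any symmetry assumption, we prove that the particle system rescaled at a point of the wall converges, with all its correlation functions, to a point process in the half plane which depends on $\beta$ only. The limit is characterized as the unique solution of the Dobrushin--Lanford--Ruelle equations with polylogarithmic charge fluctuations. In the determinantal case it is the edge process of truncated unitary matrices.
\end{abstract}

\maketitle

\section{Introduction}

The Coulomb gas of $N$ particles confined to a closed set $\calD\subset\C$, with external potential $Q$ and inverse temperature $\beta>0$, has the distribution
\begin{equation}\label{Gibbs}
\Prob_{N,\beta}(\zeta_1,\dots,\zeta_N)=\frac1{Z_{N,\beta}}\prod_{j<k}|\zeta_j-\zeta_k|^{\beta}\prod_{j=1}^Ne^{-\frac\beta2NQ(\zeta_j)}\,\1_\calD(\zeta_j).
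\end{equation}
In this normalization the gas is determinantal at $\beta=2$, which is called $\beta=1$ in \cite{Seo}. When the constraint is effective, a positive fraction of the particles gathers along the hard wall $\partial\calD$, at mutual distances of order $1/N$. We ask for the statistics of the gas on this scale.

For $\beta=2$ the answer is known. Seo \cite{Seo} showed, for radially symmetric potentials and a circular wall, that the rescaled system converges to the determinantal process with the kernel
\begin{equation}\label{K2}
K(z,w)=4\pi\int_0^1t\,e^{2\pi it(z-\bar w)}\,dt,\qquad \im z,\ \im w>0,
\end{equation}
written here for Lebesgue measure and one particle per unit length of wall. The same kernel describes truncated unitary matrices \cite{ZS}. Finer radial asymptotics were found in \cite{ACC}, and Cronvall and Wennman \cite{CW} proved that \eqref{K2} is universal for real-analytic potentials and walls without symmetry.

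For other values of $\beta$ there is no correlation kernel. In the bulk of a planar gas one has local laws, Gaussian fluctuations and subsequential microscopic limits at every temperature \cite{AS,BBNY,LS,Th}. Uniqueness of the microscopic limit is a question about phase transitions, and in the bulk it is widely expected to fail at low temperature.

In this paper we show that at a hard wall the microscopic limit exists and is universal for \emph{every} $\beta>0$. We are not aware of an earlier result of this kind for a planar Coulomb gas at all temperatures.

The main point is that the layer of particles along the wall cannot have two phases. The layer is nearly one-dimensional, but two features place it on the borderline. The interaction along the wall is logarithmic. Moreover, the density at distance $y$ from the wall may decay as slowly as $y^{-2}$, as it does for \eqref{K2}, so that every dyadic height contributes equally to the interaction across a cut. Inserting a stretch of length $L$ of one phase into another therefore costs an energy which can be of order $\log L$ at best, while the positions of the two interfaces carry the entropy $2\log L$. The constants have to be compared. We first remove the logarithmic interaction along the wall by an almost conformal transport, which leaves only the Green energy across the interfaces. We then give the interfaces a random direction. By Crofton's formula the mean cost becomes a negative definite form plus a short-range remainder, and we show that it is at most $1.82\log L$ on average over $L$, whatever the value of $\beta$. For $\beta<2$, vertical interfaces and a variance bound take the place of this last step.

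The paper is organized as follows. Section \ref{sec:main} contains the setting and the results. In Section \ref{sec:lim} we use Ward's identity to construct subsequential limits. Section \ref{sec:tr} treats transports along the wall. In Section \ref{sec:ex} we show that two distinct phases would force a cut to be expensive, and in Section \ref{sec:cut} we show that it is not.

\subsection*{Notation}
$\HH$ is the upper half plane, and we write $z=x+iy$, $w=x'+iy'$. $D(z,r)$ is an open disk, $\lambda$ is Lebesgue measure on $\R$, and $\|\cdot\|_m$ is the $L^m$ norm of a random variable. A configuration is identified with its counting measure, and $X-a$ is its translate by $-a$. We write
$$G(z,w)=\log\Big|\frac{z-\bar w}{z-w}\Big|,\qquad \langle f,g\rangle=\frac12\iint_{\R^2}\frac{(f(x)-f(x'))(g(x)-g(x'))}{(x-x')^2}\,dx\,dx'.$$
Thus $\langle f,g\rangle=\pi\int g\,|\partial_x|f$ is the mutual logarithmic energy of the charges $f'$ and $g'$. \emph{Whitney squares} are the squares $[k2^j,(k+1)2^j)\times[2^j,2^{j+1})$ with $j\ge0$, $k\in\Z$, and \emph{unit squares} are the squares $[k,k+1)\times[0,1)$. We fix a smooth even function $\psi$ with $\1_{[-1/2,1/2]}\le\psi\le\1_{[-1,1]}$.

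\section{Coulomb gases at a hard wall}\label{sec:main}

\subsection{Equilibrium measures and regular wall points}
Let $\calD$ be the closure of an open set bounded by finitely many disjoint smooth Jordan curves. Let $Q$ be real and $C^2$ in a neighborhood of $\calD$. If $\calD$ is unbounded, assume that $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. Put $U^\mu(\zeta)=-\int\log|\zeta-\zeta'|\,d\mu(\zeta')$. The equilibrium measure $\sigma$ minimizes $\int(U^\mu+Q)\,d\mu$ among probability measures on $\calD$. The only asymptotic result on \eqref{Gibbs} that we use is the classical fact that $\mu_N=N^{-1}\sum\delta_{\zeta_j}$ converges weakly to $\sigma$ in probability; see \cite{BLW,GZ}.

\begin{def*}
A point $p\in\partial\calD$ is a \emph{regular wall point} if the following holds in a neighborhood of $p$.
\begin{enumerate}
\item $\partial\calD$ is real-analytic.
\item $\sigma$ is the sum of a measure with bounded area density and a measure $\omega\,|d\zeta|$ on $\partial\calD$, where $\omega$ is H\"older continuous and $\omega(p)>0$.
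\item $Q+2U^\sigma$ is constant on $\calD$.
\end{enumerate}
\end{def*}

This covers the circular walls of \cite{Seo} and the analytic walls inside a droplet of \cite{CW}, and hence gases conditioned to have a hole. It also covers the gas with $Q=0$ in an analytic Jordan domain.

\subsection{Scaling limits}
Let $\mathrm n$ be the inward unit normal at $p$. Define the rescaled system $X_N=\{z_j\}$ by
$$\zeta_j=p-\frac{i\,\mathrm n\,z_j}{N\omega(p)},$$
and let $R_{N,k}$ be its $k$-point correlation function.

\begin{thm}\label{thm:1}
For every $\beta>0$ there is a point process $\mathrm{Wall}_\beta$ in $\HH$ with the following property. For all $\calD$ and $Q$ as above and every regular wall point $p$, the system $X_N$ converges in distribution to $\mathrm{Wall}_\beta$ as $N\to\infty$. For each $k$, the function $R_{N,k}$ converges to the $k$-point function of $\mathrm{Wall}_\beta$, uniformly on compact subsets of $\HH^k$.
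\end{thm}

No averaging over $p$ and no subsequence is needed. By \cite{Seo}, $\mathrm{Wall}_2$ is the determinantal process with kernel \eqref{K2}.

\begin{rmk*}
We do not obtain a closed formula for the correlation functions when $\beta\ne2$. We also do not treat the additional logarithmic singularity at the wall which is allowed in \cite{Seo}.
\end{rmk*}

\subsection{The DLR equations}
For a configuration $X$ in $\overline\HH$, define $h_X$ by $h_X(0)=0$ and
$$h_X(b)-h_X(a)=X\big((a,b]\times[0,\infty)\big)-(b-a),\qquad a<b.$$
Put $n_X(a,r)=X(\{|x-a|\le r,\ y\ge r\})$ and
$$M_\kappa(X)=1+\sup_{a\in\R,\ r\ge1}\frac{|h_X(a)|+n_X(a,r)}{\log^\kappa(e+|a|+r)}.$$
Sums and integrals that do not converge absolutely are understood as limits over $|x|\le R$, $R\to\infty$. If $M_\kappa(X)<\infty$ and $f$ is smooth with $|f|+|z||\nabla f|=O(1/|z|)$, then
\begin{equation}\label{strings}
\int f\,d(X-\lambda)=\sum_j\int_0^{y_j}\partial_yf(x_j+iy)\,dy-\int_\R h_X\,\partial_xf\,dx .
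\end{equation}
The right side is at most $\int|\nabla f|\,d\mm$ in modulus, where $\mm$ is the sum of $|h_X|\,dx$ and length measure on the vertical segments $[x_j,z_j]$. Counting the points in each dyadic range of heights gives
\begin{equation}\label{ball}
\mm(D(z,r))\le CM_\kappa(X)\,r\log^{\kappa+1}(e+|z|+r),\qquad z\in\overline\HH,\ r>0 .
\end{equation}
In particular, the formal Hamiltonian
$$H(X)=-\sum_{j<k}\log|z_j-z_k|+\pi\sum_jy_j$$
changes by a well-defined amount when finitely many points are moved.

\begin{def*}
A \emph{wall state} is the law of a random configuration $X$ in $\overline\HH$ such that:
\begin{enumerate}
\item for some $\kappa$, the variable $M(X)=M_\kappa(X)$ has finite moments of all orders;
\item for every box $\Lambda=[-R,R]\times[0,R]$, given $X|_{\Lambda^c}$ and $X(\Lambda)$, the points in $\Lambda$ have density proportional to $e^{-\beta H}$.
\end{enumerate}
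\end{def*}

Condition (2) is the canonical Dobrushin--Lanford--Ruelle (DLR) equation. The tail $\sigma$-field $\mathcal T$ is the intersection over all $\Lambda$ of the $\sigma$-fields generated by $X|_{\Lambda^c}$ and $X(\Lambda)$. A wall state conditioned on a tail event of positive probability is again a wall state.

\begin{thm}\label{thm:2}
For every $\beta>0$ there is exactly one wall state, and it is the law of $\mathrm{Wall}_\beta$. It is invariant under real translations and under $z\mapsto-\bar z$, and it is trivial on $\mathcal T$.
\end{thm}

\subsection{Comments and related works}

\subsubsection{Counterions at a charged wall}
The Hamiltonian $H$ describes counterions attracted by a uniformly charged line. \v Samaj and Trizac \cite{ST} studied this model at $\beta=2,4,6$, partly numerically, and found that the decay of the density changes with the temperature. The splitting of the energy into a Green part and a balayage part is classical. It is used in \cite{Li} to predict a change in screening at $\beta=4$. Theorem \ref{thm:2} shows that such changes are never accompanied by coexistence of wall states.

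\subsubsection{One-dimensional log-gases}
Theorem \ref{thm:1} is a planar counterpart of bulk universality for $\beta$-ensembles \cite{BEY}. The process $\mathrm{Sine}_\beta$ satisfies DLR equations \cite{DHLM}. It has been characterized by its free energy \cite{EHL}, by the DLR equations \cite{As,CL} and by loop equations \cite{BH}. The convexity of $-\log|x|$ on the half line, on which \cite{BEY,EHL} rest, has no analogue once the particles can leave the line.

\subsubsection{Earlier ideas used in the proof}
Lemma \ref{lem:count} is a variant of Thoma's isotropic averaging \cite{Th}. Lemma \ref{lem:local} adapts the use of loop equations for high moments by Bourgade, Mody and Pain \cite{BMP}. Lemma \ref{lem:stat} follows Fr\"ohlich and Pfister \cite{FP}; for log-gases see \cite{Le,CL}. The comparison of the energy and the entropy of interfaces goes back to Landau and Thouless; see \cite{SS}. Lemma \ref{lem:var} is proved by Oppenheim's trickle-down argument \cite{Op}. Related concentration and covariance bounds are used by Boursier and Lebl\'e \cite{BL} to establish a fluid phase in the bulk.

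\section{Limiting point processes at the wall}\label{sec:lim}

\subsection{Counting particles away from the wall}

\begin{lem}\label{lem:count}
Let $X$ consist of $n$ points in a disk $U$ with density proportional to $\prod_{j<k}|z_j-z_k|^\beta\prod_je^{u(z_j)+g(z_j)}$, where $u$ is harmonic and $|g|\le1$. Then $\|X(\frac12U)\|_m\le Cm$ for all $m\ge1$, and the one-point function is at most $C/\operatorname{area}(U)$ on $\frac14U$. The constant depends only on $\beta$.
\end{lem}

\begin{proof}
Let $d(z)=\dist(z,\partial U)$ and $\mathcal N=\sup_z\|X(D(z,d(z)/4))\|_m\le n$. The $m$-point function has the form $\prod_{j<k\le m}|z_j-z_k|^\beta\,e^{\sum g(z_j)}\,\Phi$ with $\Phi$ plurisubharmonic. The circular means of $\theta\mapsto\Phi(z+\theta(z_1-z),\dots,z+\theta(z_m-z))$ increase with $|\theta|$. So the $m$th factorial moment of $X(D(z,d/4))$ is at most $e^{2m}2^{-\beta\binom m2}$ times that of $X(D(z,d/2))$. The larger disk is covered by a bounded number of disks $D(z',d(z')/4)$. Since $k^m\le(2m)^m+2^mk(k-1)\cdots(k-m+1)$ for integers $k\geq0$,
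$$\mathcal N^m\le(2m)^m+2^{-\beta\binom m2}(C\mathcal N)^m .$$
For $m\ge m_0(\beta)$ the last term can be absorbed, and $\mathcal N\le4m$. The bound on the one-point function follows from the sub-mean value inequality.
\end{proof}

\subsection{Ward's identity and a local law}
Let $\phi$ be a conformal map near $0$ which sends $\HH$ into $\calD$ and $\R$ into $\partial\calD$, with $\phi(0)=p$ and $\phi'(0)=-i\mathrm n/\omega(p)$. For small $r$, we describe the particles in $\phi(D(0,2r))$ by $z_j=N\phi^{-1}(\zeta_j)$. On compact sets this differs from the rescaling in Theorem \ref{thm:1} by $O(1/N)$ in $C^1$, so we keep the name $X_N$. Given the other particles $\zeta_l$, the $z_j$ have a density $\prod|z_j-z_k|^\beta e^{\beta\mathcal U}$, where
\begin{equation}\label{force}
2\partial_{z_j}\mathcal U=F+O\big(C_r(1+|z_j|)/N\big),\qquad|z_j|\le rN,
\end{equation}
$$F=\frac1N\sum_k\partial_a\log\frac{\phi(a)-\phi(z_k/N)}{a-z_k/N}\Big|_{a=0}+\frac1N\sum_l\frac{\phi'(0)}{p-\zeta_l}-\phi'(0)\,\partial Q(p).$$
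Note that $|F|\le C_r$ and $|\nabla_{z_j}F|\le C_rN^{-2}$. Define
$$s(w)=s_N(w)=\sum_j\frac1{\bar z_j-w}-\re F,\qquad w\in\HH .$$

Let $w_*=i\varepsilon N$ with $\varepsilon\ll r$. Up to $O(C_r\varepsilon)$, the number
$$\sum_j\frac1{\bar w_*-z_j}+F=-\overline{s(w_*)}+i\im F$$
is $-\phi'(-i\varepsilon)$ times the value of $\partial(Q+2U^{\mu_N})$ at the exterior point $\phi(-i\varepsilon)$. At a regular wall point the interior limit of $\partial(Q+2U^\sigma)$ is zero. By the jump relation for a single layer, the number above therefore tends to $2\pi i$ as $N\to\infty$ and then $\varepsilon\to0$. In the same limit, the Poisson integral $\im s(w_*)$ tends to $\pi+O(r)$. For fixed $r$ and $\varepsilon$ these variables are bounded. We can thus let $r=r_N$ and $\varepsilon=\varepsilon_N$ tend to zero so slowly that $\varepsilon N\to\infty$, $C_rr^{-3}\sqrt\varepsilon\to0$ and
\begin{equation}\label{macro}
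s(w_*)=i\pi+o(1),\qquad\im F=\pi+o(1).
\end{equation}
In this section $o(1)$ denotes a variable which tends to zero in every $L^m$ as $N\to\infty$.

For $\eta=\im w\ge1$, put $\vartheta(w)=\sum_j(1+y_j)|\bar z_j-w|^{-2}\le\im s(w)$. On disks of radius $cN^{-1/2}$ the function $NQ$ is harmonic up to a small error. By Lemma \ref{lem:count}, a Whitney square $W$ thus satisfies $\|X_N(W)\|_m\le Cm(1+\operatorname{area}(W)/N)$. Separating the points with $y_j<1$ and summing over the squares, we get
\begin{equation}\label{theta}
\vartheta(w)\le\frac2\eta\im s(w)+\vartheta'(w),\qquad\|\vartheta'(w)\|_m\le Cm\Big(\frac{\log(2+\eta)}\eta+r\Big).
\end{equation}

\begin{lem}\label{lem:local}
For every fixed $w$ with $\eta=\im w\ge1$ and every $m\geq1$,
$$\limsup_{N\to\infty}\|s(w)-i\pi\|_m\le Cm^2\,\frac{\log(2+\eta)}\eta .$$
\end{lem}

\begin{proof}
Let
$$v_w(z)=\frac{1-\psi(2|z-w|/\im w)}{z-w},\qquad\tilde v_w(z)=\frac1{\bar z-w}.$$
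Put $v=\psi(|z|/rN)(v_w-v_{w_*})$, and define $\tilde v$ in the same way. Since $v=\tilde v$ on $\R$, the complex vector field $\mathcal V=\sum_j(v(z_j)\partial_{z_j}+\tilde v(z_j)\bar\partial_{z_j})$ is tangent to the wall. Integration by parts gives Ward's identity $\E[\mathcal W\Phi+\mathcal V\Phi]=0$ for smooth $\Phi$, where
$$\mathcal W=\sum_j(\partial v+\bar\partial\tilde v)(z_j)+\frac\beta4\sum_{j\ne k}\Big(\frac{v(z_j)-v(z_k)}{z_j-z_k}+\frac{\tilde v(z_j)-\tilde v(z_k)}{\bar z_j-\bar z_k}\Big)+\beta\,\mathcal V\mathcal U .$$

We first remove the outer cut-off. This changes $v$ and $\tilde v$ by functions of size $O(\varepsilon r^{-2}N^{-1})$ with Lipschitz constant $O(\varepsilon r^{-3}N^{-2})$, which costs $o(1)$. By the Cauchy--Schwarz inequality, the error term in \eqref{force} contributes at most a constant times
$$C_r\varepsilon\sum_j|\bar z_j-w_*|^{-1}\le C_r\sqrt{\varepsilon\im s(w_*)}=o(1).$$

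Next, the difference quotient of $\tilde v_w$ in $\mathcal W$ equals $-\tilde v_w(z_j)\tilde v_w(z_k)$. That of $v_w$ equals $-v_w(z_j)v_w(z_k)$ unless one point, say $z_j$, lies in $D(w,\eta/2)$, and then the error is $O(|\bar z_k-w|^{-2})$. This disk contains $O(\eta\vartheta(w))$ points, so these errors add up to $O(\vartheta\im s)$. The diagonal and divergence terms are $O(\vartheta)$. With $a=\sum v_w(z_j)$ and $b=\sum\tilde v_w(z_j)$, the pole $w$ therefore contributes
$$-\frac\beta4\big((a-F)^2+(b-\bar F)^2-F^2-\bar F^2\big)+O\big(\vartheta(1+|s|)\big).$$
Here $b=s+\re F$ and $a=b+O(\vartheta)$, and $(b-F)^2+(b-\bar F)^2=2s^2-2(\im F)^2$. Subtract the same expression at $w_*$ and use \eqref{macro} and \eqref{theta}. Writing $f=s(w)^2+\pi^2$, we obtain
$$\mathcal W=-\frac\beta2f+O\big((\vartheta(w)+o(1))(1+|s(w)|)\big).$$
Also $|\mathcal Vs(w)|\le C\eta^{-2}\im s(w)+o(1)$.

Take $\Phi=\bar f|f|^{2m-2}$ and write $\alpha=\|f\|_{2m}$. Since $|s|^2\le|f|+\pi^2$, H\"older's inequality gives
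$$\alpha^2\le C\alpha\Big(\frac{1+\alpha}\eta+(\|\vartheta'\|_{4m}+o(1))(1+\sqrt\alpha)\Big)+Cm\,(\eta^{-2}+o(1))(1+\alpha).$$
For $\eta$ larger than a constant $\eta_0$, this yields $\alpha\le Cm^2\eta^{-1}\log(2+\eta)+o(1)$. As $\im s\geq0$, we have $|s-i\pi|\le|f|/\pi$. For $1\le\eta\le\eta_0$, use $|s'(w)|\le\im s(w)/\eta$.
\end{proof}

\subsection{Passage to the limit}
Let $\operatorname{hm}(z,J)$ be the harmonic measure in $\HH$ of an interval $J$, and let $d$ be the distance from $z$ to the endpoints of $J$. Unless $x\in J$ and $y>|J|$, we have the elementary bound
\begin{equation}\label{hm}
|\1_J(x)-\operatorname{hm}(z,J)|\le C\,\frac{y\,|J|}{d\,(d+|J|)}.
\end{equation}

\begin{prop}\label{prop:lim}
Every subsequence of $X_N$ has a further subsequence which converges in distribution to a wall state. Along it, the correlation functions converge locally uniformly in $\HH^k$.
\end{prop}

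\begin{proof}
The number of points in a bounded set is at most $C\im s_N(i)$. So the pairs $(X_N,s_N)$ are tight. Let $(X,s)$ be a limit, realized as an almost sure limit. We have $\sum_{|z_j|>R}(1+y_j)|z_j|^{-2}\le C\vartheta(iR)$, which is small for large $R$ by \eqref{theta} and Lemma \ref{lem:local}. Therefore
$$s'(w)=\sum_j(\bar z_j-w)^{-2},\qquad\im s(w)=\sum_j\im\,(\bar z_j-w)^{-1},$$
and $s$ satisfies the bound of Lemma \ref{lem:local}.

We check the moment condition. By Lemma \ref{lem:count}, $\|X(W)\|_m\le Cm$ for Whitney squares, and the intensity of $X$ is at most $Cy^{-2}$. A square of side about $2^kr$ thus contains a point with $|x-a|\le r$ with probability $O(2^{-k})$. Hence $\|n_X(a,r)\|_m\le Cm\sum_k2^{-k/2m}\le Cm^2$. The number of points in a unit square is controlled by $\im s$ at height $1$.

Let $J$ be an interval with $|J|\ge1$. Then $\sum_j\operatorname{hm}(z_j+i,J)=\frac1\pi\im\int_Js(x+i)\,dx$. Moving the contour up to height $|J|$ shows that this is $|J|+O(m^2\log^2(2+|J|))$ in $L^m$. Summing \eqref{hm} over squares shows that it differs from $X(J\times[0,\infty))$ by an error of the same order. A union bound over integers $a$ and dyadic $r$, with $m$ a large multiple of $\log(e+|a|+r)$, now shows that $M_5(X)$ has all moments.

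By \eqref{strings}, the principal value $\sum_j(\bar z_j-w)^{-1}$ tends to $i\pi$ as $w\to i\infty$. So it equals $s(w)$. Together with \eqref{macro}, this gives
$$\sum_{z_k\in X_N\setminus\Lambda}\frac1{z-z_k}+F\ \longrightarrow\sum_{z_k\in X\setminus\Lambda}\frac1{z-z_k}+i\pi$$
locally uniformly away from the poles, for all but countably many boxes $\Lambda$. Since $2\partial(-\pi y)=i\pi$, it follows from \eqref{force} that the conditional densities in $\Lambda$ converge to those prescribed by $H$. This proves the DLR equations.

The conditional $k$-point functions converge locally uniformly inside $\Lambda$ as well. On compact sets they are at most $CX_N(\Lambda)^k$, by the sub-mean value inequality. These bounds are uniformly integrable, so we may take expectations.
\end{proof}

Theorems \ref{thm:1} and \ref{thm:2} will follow once we know that there is at most one wall state.

\section{Transport along the wall}\label{sec:tr}

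From now on $t$ is a large parameter, and
\begin{equation}\label{range}
r_0=e^{(\log t)^2},\qquad r_1=r_0^2,\qquad t^{1/4}\le\log L\le t^2,\qquad|\tau|\le t^8 .
\end{equation}
Estimates are uniform in $L$ and $\tau$. The symbol $\PP$ stands for a power $t^C$, where $C$ may change from line to line. Thus $\PP/r_0^c\to0$ for every $c>0$.

We call $0$ and $L$ the \emph{junctions}, and put $d(x)=\dist(x,\{0,L\})$. Fix a smooth function $\varrho$ on $\R$ with $\varrho\le r_0+d\le2\varrho$ and $|\varrho^{(k)}|\le C_k\varrho^{1-k}$. Set $\varrho(z)=\varrho(x)+|y|$.

A real function $\xi$ supported in $[-L^6,L^6]$ is \emph{admissible} if $|\xi^{(k)}|\le\PP\varrho^{-k}$ for $0\le k\le4$. It defines a diffeomorphism of $\overline\HH$,
$$T_\xi z=z+v(z),\qquad v(z)=\big(\xi(x)+iy\xi'(x)\big)\,\psi\big(t^9y/\varrho(x)\big).$$
The same formula defines $v$ on $\C$, with $v(\bar z)=\overline{v(z)}$ and
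\begin{equation}\label{vb}
|\nabla^kv|\le\PP\varrho^{-k}\quad(k\le3),\qquad|\bar\partial v|\le\PP|y|\varrho^{-2}.
\end{equation}
Let $U_\xi(z)=\int\log|z-x'|\,\xi'(x')\,dx'$.

\begin{lem}\label{lem:tr}
If $\xi$ is admissible and $M(Z)\le\PP$, then $\sum_{z\in Z}\log\det DT_\xi(z)=O(\PP/r_0)$ and
$$H(T_\xi Z)-H(Z)=\frac12\langle\xi,\xi\rangle+\int U_\xi\,d(Z-\lambda)+O(\PP/r_0).$$
\end{lem}

\begin{proof}
By \eqref{strings} and \eqref{ball},
\begin{equation}\label{lin}
|\nabla f|\le\PP\varrho^{-2}\quad\Longrightarrow\quad\int f\,d(Z-\lambda)=O(\PP/r_0).
\end{equation}
This applies to $\log\det DT_\xi$, which equals $2\xi'+O(\PP\varrho^{-2})$ on $\R$. The first claim follows.

Put $q(z,w)=(v(z)-v(w))/(z-w)$ and $\ell=\log|1+q|$. The change of energy is
$$-\frac12\sum_{j\ne k}\ell(z_j,z_k)+\pi\sum_j\im v(z_j).$$
Write $R=\varrho(z)+\varrho(w)+|z-w|$. Then $|q|\le\PP/R$. If $|z-w|\ge\frac14(|y|+|y'|)$, then both $q$ and $\ell$ satisfy
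\begin{equation}\label{qb}
|\nabla_z\,\cdot\,|\le\frac\PP{\varrho(z)R},\qquad|\nabla_z\nabla_w\,\cdot\,|\le\frac\PP{\varrho(z)\varrho(w)|z-w|}.
\end{equation}
For $|z-w|\ge cR$ this is immediate from \eqref{vb}. Otherwise, differentiate
\begin{equation}\label{qrep}
q(z,w)=\int_0^1\partial v(z_\theta)\,d\theta+\frac{\bar z-\bar w}{z-w}\int_0^1\bar\partial v(z_\theta)\,d\theta,\qquad z_\theta=\theta z+(1-\theta)w.
\end{equation}
On $\R^2$ we have the better bound $|\partial_x\partial_{x'}\ell|\le\PP/(\varrho(x)\varrho(x')R)$.

Let $\Gamma(z,w)$ be $1/(\varrho(z)\varrho(w)R)$ if both points are real, and $1/(\varrho(z)\varrho(w)|z-\bar w|)$ otherwise. Summing \eqref{ball} over dyadic shells bounds $\int\Gamma(z,w)\,d\mm(w)$ by $\PP\varrho(z)^{-2}$ times powers of $\log(e+|z|)$ and, off the axis, $1+|\log y|$. Hence
\begin{equation}\label{Gam}
\iint\Gamma\,d\mm\,d\mm\le\PP/r_0 .
\end{equation}

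We claim that $|\ell(z,w)-\ell(z,\bar w)|$ is at most $\PP$ times the integral of $\Gamma$ over $[x,z]\times[x',w]$. The difference is symmetric and vanishes if either point is real. Assume $y'\le y$. If $|x-x'|\ge y+y'$, integrate the second bound in \eqref{qb}. If $|x-x'|<y+y'$ and $y'\le y/2$, integrate the first bound from $\bar w$ to $w$. In the remaining case, \eqref{qrep} shows that both quotients are $\partial v(z)+O(\PP y\varrho(z)^{-2})$. This proves the claim.

By \eqref{Gam} we may thus replace $\ell(z_j,z_k)$ by $\ell(z_j,\bar z_k)$. We may also add the terms $j=k$, by \eqref{lin} and because $\ell(x,x)=\xi'+O(\PP\varrho^{-2})$. Now expand $Z=\lambda+(Z-\lambda)$ in both variables. The term quadratic in $Z-\lambda$ is $O(\PP/r_0)$, by \eqref{strings} in each variable, \eqref{qb} and \eqref{Gam}.

In the linear term we may replace $\ell$ by $\re q$, by \eqref{qb} and \eqref{lin}. Moreover,
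$$\re\int_\R q(z,x')\,dx'=\pi\im v(z)-U_\xi(z).$$
So the linear term and $\pi\sum\im v(z_j)$ together give $\int U_\xi\,d(Z-\lambda)$. Finally $\iint_{\R^2}q=0$, and therefore
$$-\frac12\iint_{\R^2}\ell=\frac14\iint_{\R^2}q^2+O(\PP/r_0)=\frac12\langle\xi,\xi\rangle+O(\PP/r_0).\qedhere$$
\end{proof}

\begin{lem}\label{lem:stat}
Every wall state is invariant under real translations.
\end{lem}

\begin{proof}
Fix $b\in\R$ and take $L=e^t$, $\xi(x)=b\,\psi(\log_+|x|/\log L)$. Then $\xi$ is admissible and $\langle\xi,\xi\rangle=O(1/t)$. By the DLR equations, $\E f(X)=\E[f(T_{\pm\xi}X)D_\pm]$ for bounded $f$, where
$$D_\pm=e^{-\beta(H(T_{\pm\xi}X)-H(X))}\prod_{z\in X}\det DT_{\pm\xi}(z).$$
By Lemma \ref{lem:tr}, $D_+D_-\to1$ in probability. Since $\E D_\pm=1$, Fatou's lemma gives $\E(\sqrt{D_+}-\sqrt{D_-})^2\to0$. So $D_+\to1$ in probability, and hence in $L^1$. On any fixed bounded set, $T_\xi$ is eventually the translation by $b$.
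\end{proof}

Consequently the intensity of a wall state is a function $\rho(y)$, with $\int_0^\infty\rho=1$. By Lemma \ref{lem:count}, $\rho(y)\le Cy^{-2}$. The numbers of points in Whitney squares and in unit squares have uniformly bounded moments of each order.

\section{Exchanging two phases}\label{sec:ex}

\subsection{Cuts}
Consider the strip which is vertical up to height $r_1$ and slanted above it,
$$A=\{z\in\HH:0<u(z)<L\},\qquad u(z)=x-\tau(y-r_1)_+,\qquad B=\HH\setminus A .$$
For two configurations $X$ and $Y$, define
$$\Delta=\Delta_{L,\tau}(X,Y)=-\int_A\int_BG(z,w)\,d(X-Y)(w)\,d(X-Y)(z).$$
This is the change of the total Green energy when $X$ and $Y$ exchange their points in $A$. The aim of this section is the following lower bound.

\begin{prop}\label{prop:low}
Suppose that there are two distinct wall states. Then there are independent configurations $X$ and $Y$, each distributed as a wall state, such that
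$$\frac1t\int_{t^{1/4}\le\log L\le t^2}\beta\,\E\Delta_{L,\tau}\,\frac{dL}{L^{1+1/t}}\ge(2-o(1))\,t,\qquad t\to\infty,$$
uniformly for $|\tau|\le t^8$.
\end{prop}

For now, let $X$ and $Y$ be independent with any wall states as their laws. Fix a small absolute constant $\theta>0$ and put $\delta_0=\exp(-t^{3\theta})$. The symbol $\KK$ stands for $t^{C\theta}$ with an \emph{absolute} constant $C$. It absorbs $\log(1/\delta_0)$ and every fixed power of $\log r_0$. Let $\mathcal G$ be the event on which:
\begin{enumerate}
\item[(G1)] $M(X-a)$ and $M(Y-a)$ are at most $t^\theta$ for $a=0$ and for $a\in L+\Z$ with $|a-L|\le t^{C_0}$;
\item[(G2)] neither configuration has a point in $A$ with $y>L^2$, a point with $d(x)\le\delta_0$, or a point with $d(x)\le r_0^{1/4}$ and $y\ge r_0^{1/2}$;
\item[(G3)] the real parts of the points of $Y$ with $|x-L|\le t^{C_0}$ are $4\delta_0$-separated.
\end{enumerate}
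By (G1) with $a=0$ and (G2), at most $\PP$ points lie in the symmetric difference of $A$ and the vertical strip over $[0,L]$. So $X(A)$ and $Y(A)$ are $L+O(\PP)$. We take $C_0$ larger than the exponent in this bound.

\begin{lem}\label{lem:good}
$\Prob(\mathcal G^c)$ decays faster than any power of $t$, and $\|\Delta\|_2\le\PP$.
\end{lem}

\begin{proof}
For (G1), use Lemma \ref{lem:stat} and the moments of $M$. The expected number of points violating (G2) is $O(L^{-1}+\delta_0+r_0^{-1/4})$.

For (G3), consider a point with $|x-L|\le t^{C_0}$ and $y\le r_0$. Condition on all other points, on its height, and on the unit interval containing its real part. We may assume that the other points satisfy (G1) at $a=L$, up to an additive constant. Then at most $n=t^\theta\log^Cr_0$ of them lie within distance $2$ of the segment on which the point moves. The force from the rest is $O(n)$, by \eqref{strings} and \eqref{ball}. The mean of $\log|z-z_k|$ over a unit segment is bounded below. By Jensen's inequality, the conditional density of the real part is therefore at most $e^{Cn}\le\exp(t^{2\theta})$. So, on (G1) and (G2), the expected number of points violating (G3) is at most $\PP\exp(t^{2\theta})\delta_0$.

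For the last claim, note that
\begin{equation}\label{Gb}
G(z,w)\le\frac{Cyy'}{|z-\bar w|^2}\log\Big(e+\frac y{|z-w|}\Big).
\end{equation}
For $z\in A$ and $w\in B$ we have $|z-w|\ge d(u(z))/(1+|\tau|)$, and the probability that some point has $d(u(z))<\epsilon$ is $O(\epsilon)$. This controls the logarithm. Now sum over pairs of squares by Minkowski's inequality. For given dyadic sides and given dyadic distance, the pairs meeting $A\times B$ contribute $O(1+|\tau|)$ to the sum of $yy'/|z-\bar w|^2$. Beyond the scale $L^3$ the contributions decay geometrically, since a square of side $y>L$ contains a point of $A$ with probability $O(L/y)$.
\end{proof}

\subsection{The exchange map}

\begin{lem}\label{lem:ex}
There is a map $\Psi:(X,Y)\mapsto(X',Y')$, defined on $\mathcal G$, with the following properties.
\begin{enumerate}
\item $X'=T_\xi(X|_B+\hat Y|_A)$, where $T_{-\chi}\hat Y=Y$ and $\xi,\chi$ are admissible.
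\item For every event $\mathcal E\subset\mathcal G$ and every $\gamma\in\R$,
$$\Prob(\mathcal E\cap\{\beta\Delta\le\gamma\})\le e^{\gamma+\sqrt t}\,\Prob(\Psi(\mathcal E)).$$
\end{enumerate}
\end{lem}

\begin{proof}
An admissible transport moves only points with $y\le t^{-9}\varrho(x)$, and moves them by at most $\PP$. Since $|\tau|\le t^8$, such a point lies in $A$ exactly when $x\in I=(0,L)$. Our transports will be translations near the junctions. By (G2), the only points that can cross $\partial A$ are then translated rigidly.

\medskip\noindent\emph{Step 1: matching the numbers of points.}
Let $\chi(x)=b\,\psi(2(x-L)/L)$ and $\hat Y=T_{-\chi}^{-1}Y$. By (G3) we can choose $b\in\delta_0\Z$, $|b|\le t^{C_0}$, so that $\hat Y(A)=X(A)$ and $\hat Y$ has no point with $d(x)\le\delta_0$. We have $M(\hat Y)\le\PP$. Within distance $L/8$ of the junction $L$, the configuration $\hat Y$ is a translate of $Y$, apart from horizontal shifts by at most $\PP$ of points at height at least $r_0/\PP$. So within this distance of either junction, the counting bounds in (G1) hold for $\hat Y$ with $\KK$ in place of $t^\theta$.

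We claim that
\begin{equation}\label{hat}
\Delta(X,\hat Y)=\Delta(X,Y)+O(\KK).
\end{equation}
For a pair on opposite sides of the cut, put $R=|z-L|+|w-L|$. If $R\le r_1$, then $|z-\bar w|\ge cR$ and $|z-w|\ge\delta_0$. By \eqref{Gb} and \eqref{ball}, these pairs contribute $O(\KK)$ to either side of \eqref{hat}. Now let $R>r_1$. At most $\PP$ points change sides, all below height $r_0^{1/2}$, and their pairs contribute $O(\PP r_0^{1/2}/r_1)$. Any other pair containing a moved point has $|z-w|\ge R/\PP$, so its Green function changes by at most $\PP yy'R^{-2}(R^{-1}+L^{-1})$. By \eqref{ball} these changes add up to $O(\PP/r_1)$.

\medskip\noindent\emph{Step 2: the change of energy.}
Put $X^*=X|_B+\hat Y|_A$ and $Y^*=\hat Y|_B+X|_A$. Both have $M\le\PP$. For an admissible $\xi$, to be chosen below, let
$$X'=T_\xi X^*,\qquad Y'=T_{-\xi-\chi}Y^* .$$
Let $\nu=X-\hat Y$. Let $\Theta_A$ and $\Theta_B$ be primitives of the balayages of $\nu|_A$ and $\nu|_B$ onto $\R$. Since $\nu(A)=0$, we can take $\Theta_A(\pm\infty)=0$.

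We have $-\log|z-w|=G(z,w)-\log|z-\bar w|$, and $-\log|z-\bar w|$ is the mutual energy of the harmonic measures of $z$ and $w$. Hence
$$H(X^*)-H(X)+H(Y^*)-H(\hat Y)=\Delta(X,\hat Y)-\langle\Theta_A,\Theta_B\rangle .$$
Since $U_\xi$ is bounded and harmonic in $\HH$, we have $\int_AU_\xi\,d\nu=-\langle\xi,\Theta_A\rangle$, and similarly for $B$ and for $\chi$. Apply Lemma \ref{lem:tr} to $X^*\mapsto X'$, $Y^*\mapsto Y'$ and $\hat Y\mapsto Y$. The three transports change the energy by
$$\langle\xi,\xi\rangle+\langle\xi,\chi\rangle+\langle\xi,\Theta_A-\Theta_B\rangle+\langle\chi,\Theta_A\rangle+o(1).$$
With $\Theta=\Theta_B-\chi$, we obtain
\begin{equation}\label{total}
H(X')-H(X)+H(Y')-H(Y)=\Delta(X,\hat Y)+\langle\Theta_A+\xi,\ \xi-\Theta\rangle+o(1).
\end{equation}
The pairing would vanish if $\xi=-\Theta_A$ off $I$ and $|\partial_x|(\xi-\Theta)=0$ on $I$. We shall use a regularized version of this choice.

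\medskip\noindent\emph{Step 3: the choice of $\xi$.}
Let $a$ be a junction. Comparing harmonic measure with vertical projection by \eqref{hm} and \eqref{ball}, we find for $f=\Theta_A$ and $f=\Theta$ that $|f(x)-f(a)|\le\PP\log^C(e+|x|)$. For $|x-a|\le r_0^{3/2}$ the same argument gives the bound $\KK$, because the cut is vertical below $r_1$. Therefore
\begin{equation}\label{osc}
|f(x)-f(a)|\le\min\big\{\PP\log^C(e+|x|),\ \KK(1+|x-a|/r_0)^{1/4}\big\}.
\end{equation}
Every point on the other side of the cut from $x\in\R$ is at distance at least $(\delta_0+d(x))/\PP$ from $x$. If $d(x)\le r_0^{3/2}$, the factor $\PP$ can be omitted. Differentiating the Poisson kernel and using \eqref{ball}, we get for each fixed $k\ge1$
\begin{equation}\label{der}
|\Theta_A^{(k)}|\,\1_{I^c}+|\Theta^{(k)}|\,\1_I\le\PP(\delta_0+d)^{-k},\quad\text{with $\KK$ in place of $\PP$ where }d\le r_0^{3/2}.
\end{equation}
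Where $d\le\delta_0/2$, this holds without the indicators. For $|x|\ge L^3$ and $k\geq0$ we also have $|\Theta_A^{(k)}(x)|\le\PP L^3|x|^{-1-k}$.

We first define $\xi$ on $I^c$. Using smooth cut-offs, form a function $\Theta_*$ on $I^c$ which equals $\Theta_A(-2r_0)$ on $[-2r_0,0]$ and $\Theta_A(L+2r_0)$ on $[L,L+2r_0]$, equals $\Theta_A$ where $d\ge3r_0$ and $|x|\le L^5$, and vanishes for $|x|\ge2L^5$. It depends linearly on the values of $\Theta_A$ on $I^c\cap\{d\ge2r_0\}$.

Split $\Theta_*$ into $O(\log L)$ pieces by a dyadic partition of unity, the two pieces at the junctions being multiples of fixed functions. Replace each other piece by a partial Fourier sum times a cut-off. By \eqref{der}, for any prescribed $C_1$ this gives $n\le\PP$ linear functionals $c_j$ of $\Theta_*$, bounded by the supremum norm, fixed functions $e_j$, locally constant where $d\le r_0$, and a number $\epsilon\geq1/\PP$, such that
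\begin{equation}\label{round}
\Big|\partial_x^k\Big(\Theta_*-\sum_jc_j'e_j\Big)\Big|\le t^{-C_1}\varrho^{-k}\quad(k\le4)\qquad\text{whenever }|c_j'-c_j|\le\epsilon .
\end{equation}
Among the $n+1$ grids $\epsilon(\Z+\frac l{n+1})$, $0\le l\le n$, there is one at distance at least $\epsilon/(2n+2)$ from every $c_j$. Round the $c_j$ down to this grid to get $c_j'$, and put $\xi=-\sum c_j'e_j$ on $I^c$.

To define $\xi$ on $I$, put $\Phi=\xi-\Theta$ on $I^c$. Extend $\Phi$ by M.~Riesz's formula
$$\Phi(x)=\int_{I^c}\mathcal H(x,x')\Phi(x')\,dx',\qquad\mathcal H(x,x')=\frac1{\pi|x-x'|}\sqrt{\frac{x(L-x)}{x'(x'-L)}},\qquad x\in I,$$
so that $|\partial_x|\Phi=0$ on $I$. The kernel $\mathcal H(x,\cdot)$ is a probability density, and $|\partial_x^k\mathcal H|\le C_kd(x)^{-k}\mathcal H$. If $a$ is the junction nearest to $x$, it gives mass $O(\sqrt{d(x)/R})$ to $\{|x'-a|>R\}$.

By \eqref{osc} and \eqref{der}, the function $\Phi$ therefore satisfies \eqref{osc}. Moreover, on $I$ the function $\xi_1=\Theta+\Phi$ satisfies $|\xi_1^{(k)}|\le\PP d^{-k}$ for $k\geq0$, and
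\begin{equation}\label{xi1}
|\partial_x^k(\xi_1-\xi(a))|\le\KK\,d^{-k}\min\{1,(d/\delta_0)^{1/4}\}\qquad\text{where }|x-a|\le2r_0 .
\end{equation}
On $I$ we put $\xi=\xi_1+f_1$, where $f_1=-\psi(d/2r_0)(\xi_1-\xi(a))\1_I$. Then $\xi$ is admissible, satisfies \eqref{osc}, and is constant within distance $r_0$ of each junction.

\medskip\noindent\emph{Step 4: the pairing in \eqref{total} is $O(\KK)$.}
Let $f_2$ equal $\Theta_A+\xi$ on $I^c$ and $\psi(2d/\delta_0)(\Theta_A+\xi)$ on $I$. Then $\Theta_A+\xi-f_2$ has compact support in $I$, so its pairing with $\Phi$ is zero. Since $\xi-\Theta=\Phi+f_1$,
$$\langle\Theta_A+\xi,\ \xi-\Theta\rangle=\langle f_2,\Phi\rangle+\langle f_1,\Theta_A+\xi\rangle .$$
Call $g$ a bump of size $\alpha$ and scale $r$ if it is supported in an interval $[x_0-r,x_0+r]$ and $|g^{(k)}|\le\alpha r^{-k}$ for $k\le2$. For such $g$ and any constant $c$,
$$|\langle g,f\rangle|\le C\alpha\int\frac{r\,|f(x)-c|}{r^2+(x-x_0)^2}\,dx .$$

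By \eqref{der} and \eqref{xi1}, a dyadic decomposition writes $f_1$ and $f_2$ as sums of three kinds of bumps. Those within distance $O(r_0)$ of a junction have sizes adding up to $\KK$. By the second bound in \eqref{osc} they contribute $O(\KK)$. The rounding error \eqref{round} gives $O(\log L)$ bumps of size $O(t^{-C_1})$. The cut-off at infinity gives bumps of scale $r\ge cL^5$ and size $\PP L^3/r$. By the first bound in \eqref{osc}, whose exponent does not depend on $C_1$, the last two kinds contribute $o(1)$ if $C_1$ is large. With \eqref{hat} and \eqref{total}, we conclude that
\begin{equation}\label{cost}
H(X')-H(X)+H(Y')-H(Y)=\Delta(X,Y)+O(\KK).
\end{equation}

\medskip\noindent\emph{Step 5: the change of variables.}
Call a point of $X'$ or $Y'$ \emph{inner} if it comes from $\hat Y|_A$ or $X|_A$, and \emph{outer} otherwise. By the remark at the start of the proof, the inner points can be recognized from $(X',Y')$ and four integers of size at most $\PP$: the signed numbers of points carried across each junction in each configuration. Partition $\mathcal G$ according to these integers, the shift $b$ and the index $l$ of the grid. There are at most $\PP/\delta_0\le e^{\KK}$ parts.

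We show that $\Psi$ is injective on each part. We have $\Theta_A(x)=\frac1\pi\int_A\arg(z-x)\,d\nu(z)$. The last transports move an inner point $z$ by at most $\PP$, and change its height by at most $\PP y/\varrho(z)$. For $x\in I^c$ with $d(x)\ge2r_0$, this changes $\arg(z-x)$ by at most $\PP y/\varrho(z)^2$. By \eqref{ball}, the inner points of $(X',Y')$ thus determine $\Theta_*$, and each $c_j$, up to $O(\PP/r_0)$. This is less than the distance from $c_j$ to the grid. So they determine the $c_j'$, and hence $\xi|_{I^c}$, exactly. This recovers the original outer points. These determine $\Theta$ up to a constant, and hence $\xi|_I$, which recovers the original inner points.

Once the $c_j'$ are also fixed, the map is triangular. The outer points are moved by fixed diffeomorphisms, and the inner points by diffeomorphisms which depend only on the outer points. The Jacobian is therefore the product of the one-point Jacobians, which is $1+o(1)$ by Lemma \ref{lem:tr}. Everything takes place in a fixed box, in which each configuration keeps its number of points.

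The DLR equations and \eqref{cost} now give, for each part $\mathcal G'$,
$$\Prob(\Psi(\mathcal E))\ge\E\big[\1_{\mathcal E\cap\mathcal G'}\,e^{-\beta\Delta-\KK}\big].$$
Sum over the parts, and choose $\theta$ so small that the resulting $\KK$ is at most $\sqrt t$.
\end{proof}

\subsection{The entropy of the interfaces}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Two distinct states give different means to some function $f(Z)=\exp(-\int\varphi\,dZ)$ with $0\le\varphi\in C_0^\infty(\HH)$. By Lemma \ref{lem:stat} and the ergodic theorem, the averages of $f(Z-x)$ over long intervals converge to a tail variable $\bar f(Z)$. After conditioning on tail events, we have wall states for $X$ and $Y$ and constants $c\in\R$, $c_0>0$ with $\bar f(X)\le c-c_0$ and $\bar f(Y)\ge c+c_0$.

Put $S_Z(x)=\int_0^x(f(Z-x')-c)\,dx'$. Let $\mathcal B_L$ be the set of configurations $Z$ such that
$$S_Z(x)>S_Z(0)\ \text{ for }r_0\le|x|\le L/2,\qquad S_Z(x)<S_Z(L)\ \text{ for }r_0\le|x-L|\le L/2 .$$
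Let $\mathcal E$ be the part of $\mathcal G$ on which the following holds for $Z=X$ and $Z=Y$: the average of $f(Z-x)$ over every interval of length at least $r_0/2$ with a junction as an endpoint is within $c_0/2$ of $\bar f(Z)$. Then $\Prob(\mathcal E)\to1$.

On the support of each translate of $\varphi$, an admissible transport is a translation by at most $\PP$, up to an error $O(\PP/r_0)$. For $|x-a|\le L$, it therefore changes $S_Z(x)-S_Z(a)$ by $O(\PP+\PP|x-a|/r_0)$. By part (1) of Lemma \ref{lem:ex}, it follows that $X'\in\mathcal B_L$ on $\mathcal E$.

On the other hand, $X$ is rarely in $\mathcal B_L$. Fix $L_0$, and call $a$ a minimum if $S_X(x)>S_X(a)$ for $r_0\le|x-a|\le L_0/2$. Define maxima in the same way. Two minima are either less than $r_0$ or more than $L_0/2$ apart. By translation invariance, $0$ is a minimum with probability $O(r_0/L_0)$. Likewise the maxima in $[L_0,2L_0]$ always have measure $O(r_0)$. Hence
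$$\int_{L_0}^{2L_0}\Prob(X\in\mathcal B_L)\,dL\le Cr_0^2/L_0 .$$
So $\Prob(X\in\mathcal B_L)\le e^{\sqrt t}L^{-2}$, except on a fraction $o(1)$ of each interval $[L_0,2L_0]$.

For non-exceptional $L$, Lemma \ref{lem:ex} gives
$$\Prob\big(\mathcal E\cap\{\beta\Delta\le2\log L-3\sqrt t\}\big)\le e^{-\sqrt t}.$$
For every $L$ it gives $\Prob(\mathcal G\cap\{\beta\Delta\le\gamma\})\le e^{\gamma+\sqrt t}$. Together with Lemma \ref{lem:good}, this shows that the negative part of $\beta\Delta$ has mean $O(\sqrt t)$. Thus $\beta\E\Delta\ge-C\sqrt t$ for all $L$, and $\beta\E\Delta\ge(2-o(1))\log L-C\sqrt t$ for non-exceptional $L$. Since $\frac1t\int_1^\infty L^{-1-1/t}\log L\,dL=t$, the proposition follows.
\end{proof}

\section{The energy of a cut}\label{sec:cut}

We now bound the same energy from above. Put $\delta=1/t$. For a kernel $K$ invariant under real translations and a stationary signed configuration $\nu$, write
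$$[K]_\nu=\E\sum_{z\ne w,\ 0\le\re z<1}K(z,w)\,\nu(\{z\})\,\nu(\{w\}).$$
If $K$ is positive definite and the sum converges absolutely, then the sum with the diagonal included is nonnegative. This follows by averaging over long vertical strips. The kernels $(i/(z-\bar w))^{a}$ are positive definite for $a>0$, being Laplace transforms of positive functions. Hence so are the kernels $|z-\bar w|^{-2a}$.

\subsection{Bounds on the density and the pair correlation}
Let $X$ be distributed as a wall state, with intensity $\rho$ and two-point function $R_2$. Let $G_{b}$ be the Green function of $\{y>b\}$, extended by zero.

\begin{lem}\label{lem:palm}
For $0<b<y$,
$$\beta\int G_{b}(z,w)R_2(z,w)\,d^2w\le\rho(y)\log\frac{\rho(b)}{\rho(y)} .$$
\end{lem}

\begin{proof}
Fix a large box $\Lambda$. By the DLR equations there is a positive measure $\mathbf Q$ on configurations $Z$ such that, for $z\in\Lambda$,
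$$\rho(z)=\int e^{\beta V_Z(z)}\,d\mathbf Q,\qquad\int g(w)R_2(z,w)\,d^2w=\int\sum_{w\in Z}g(w)\,e^{\beta V_Z(z)}\,d\mathbf Q .$$
Here $V_Z(z)$ is $\sum_{w\in Z\cap\Lambda}\log|z-w|$ plus a harmonic function. In particular $\rho$ is positive and subharmonic, and hence continuous in $y$.

Let $\Omega\subset\Lambda$ be a half disk based on the line $y=b$, with harmonic measure $\varpi$ at $z$. The Poisson--Jensen formula reads $\int V_Z\,d\varpi=V_Z(z)+\sum_{w\in Z}G_\Omega(z,w)$. Using Jensen's inequality twice, we get
\begin{align*}
1=\iint\frac{e^{\beta V_Z}}\rho\,d\varpi\,d\mathbf Q&\ge e^{-\int\log\rho\,d\varpi}\int e^{\beta V_Z(z)+\beta\sum G_\Omega(z,w)}\,d\mathbf Q\\
&\ge e^{-\int\log\rho\,d\varpi}\,\rho(y)\exp\Big(\frac\beta{\rho(y)}\int G_\Omega(z,w)R_2(z,w)\,d^2w\Big).
\end{align*}
Let $\Omega$ increase to $\{y>b\}$, where $\rho$ is bounded.
\end{proof}

\begin{lem}\label{lem:dens}
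As $\delta\to0$,
$$\mathcal A_X:=\int_0^\infty y^{1-\delta}\rho(y)\,dy\le\frac1{\pi\beta\delta}+O(1).$$
\end{lem}

\begin{proof}
Let $\tilde X$ consist of the points above height $1$, moved down by $1$. Its intensity is $\tilde\rho(y)=\rho(1+y)\le C(1+y)^{-2}$. Put $\mathcal M(u)=\int_1^{e^u}y\tilde\rho\,dy=O(u)$ for $u\geq0$. Apply Lemma \ref{lem:palm} with $b=1$, and use $y^2\tilde\rho\log(1/(y^2\tilde\rho))\le1$. This gives
$$\beta\,[y^{1-\delta}G]_{\tilde X}\le2\int_0^\infty ue^{-\delta u}\,d\mathcal M(u)+C/\delta .$$

For a lower bound, use $G\ge2yy'/|z-\bar w|^2$ and symmetrize. The resulting kernel is
$$yy'\cdot\frac{y^{1-\delta}+y'^{\,1-\delta}}{y+y'}\cdot\re\frac i{z-\bar w}.$$
It is positive definite, because $\cosh((1-\delta)u)/\cosh u$ has a positive Fourier transform. Its diagonal contributes $O(1/\delta)$. Replacing $\tilde X$ by its mean, we obtain
$$[y^{1-\delta}G]_{\tilde X}\ge\iint y^{1-\delta}\frac{2\pi yy'}{y+y'}\,\tilde\rho(y)\tilde\rho(y')\,dy\,dy'-\frac C\delta\ge2\pi\int_0^\infty e^{-\delta u}\mathcal M\,d\mathcal M-\frac C\delta .$$
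In the last step we used $yy'/(y+y')\ge y'-y'^2/y$ for $1\le y'\le y$.

Now regard $u$ as an exponential random variable of rate $\delta$, and integrate by parts. The two bounds give
$$\pi\beta\,\E\mathcal M^2\le\frac2\delta\Cov(\delta u,\mathcal M)+\frac C\delta\le\pi\beta\Var\mathcal M+\frac1{\pi\beta\delta^2}+\frac C\delta .$$
So $\E\mathcal M\le1/(\pi\beta\delta)+O(1)$. Finally, $\E\mathcal M=\mathcal A_X+O(1)$.
\end{proof}

In the next two subsections, $X$ and $Y$ are independent with any wall states as their laws, and $\nu=X-Y$. We write $\mathcal I(\tau)$ for the left side of the inequality in Proposition \ref{prop:low}.

\subsection{Cuts in a random direction}

\begin{lem}\label{lem:big}
If $\beta\ge2$ and $t$ is large, then $\mathcal I(\tau)\le1.82\,t$ for some $|\tau|\le t^8$.
\end{lem}

\begin{proof}
By translation invariance, for all $L>0$ and $\tau\in\R$,
$$\E\Delta_{L,\tau}=-\big[G\min\{|u(z)-u(w)|,L\}\big]_\nu .$$
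We need a crude bound. Non-adjacent squares with sides $y\le y'$ at horizontal distance $x$ have $G\le Cyy'/(x+y')^2$. On adjacent squares, $G\min\{|z-w|,L\}\le C\min\{y,L\log(2+y/L)\}$. Summing over pairs of squares gives
\begin{equation}\label{crude}
\big[G\min\{|z-w|,L\}\big]_{X+Y}\le C\min\{L^{1/2},\log^3(2+L)\}.
\end{equation}

Let $\tau=\tan\alpha$, where $\alpha\in(-\pi/2,\pi/2)$ has density proportional to $(\cos\alpha)^{1-\delta}$. By rotation invariance, the mean of $|x-\tau y|^{1-\delta}$ is $|z|^{1-\delta}$. This is the form of Crofton's formula that we need. Also
$$\delta(1-\delta)\int_0^\infty\min\{a,L\}\,L^{-1-\delta}\,dL=a^{1-\delta}.$$
Averaging $\E\Delta_{L,\tau}$ over $\tau$ and $L$ with these weights thus gives $-[G|\hat z-\hat w|^{1-\delta}]_\nu$, where $\hat z=x+i(y-r_1)_+$.

Since $|u(z)-u(w)|\le(1+|\tau|)|z-w|$, the bound \eqref{crude} shows that the parameters outside the range \eqref{range} contribute $O(1)$. Since $|\hat z-\hat w|$ and $|z-w|$ differ by at most $\min\{|z-w|,r_1\}$, it also shows that removing the hats costs $O(\log^3r_1)$. Hence the mean of $\mathcal I(\tau)\1_{|\tau|\le t^8}$ is
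\begin{equation}\label{mean}
-\frac\beta{1-\delta}\big[G|z-w|^{1-\delta}\big]_\nu+o(t).
\end{equation}

From $|z-w|=e^{-G}|z-\bar w|$ and $4yy'=(1-e^{-2G})|z-\bar w|^2$ we get the identity
$$G|z-w|^{1-\delta}=K-g,\qquad K=\frac{2yy'}{|z-\bar w|^{1+\delta}},\qquad g=K\Big(1-\frac{Ge^{\delta G}}{\sinh G}\Big).$$
The kernel $K$ is positive definite, and $K(z,z)\le y^{1-\delta}$. Therefore
\begin{equation}\label{pd}
-[K]_\nu\le\mathcal A_X+\mathcal A_Y .
\end{equation}

It remains to bound $[g]_\nu$. We have $-g\le C\delta K\min\{G,1\}$, and summation over squares gives $[K\min\{G,1\}]_{X+Y}=O(1/\delta)$. So the pairs with one point from each configuration contribute at most $O(1)$.

For the other pairs we use $1-G/\sinh G\le G/3$. This is trivial for $G\ge3$. For $G\le3$ it follows from $\sinh G/G\le1+G^2/3$ and $(1-G/3)(1+G^2/3)\le1$. Let $y\le y'$. Then
$$G=\frac12\log\Big(1+\frac{4yy'}{|z-w|^2}\Big),\qquad G_{y/2}=\frac12\log\Big(1+\frac{y(2y'-y)}{|z-w|^2}\Big).$$
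By concavity of the logarithm,
$$G_{y/2}\ge\frac{2y'-y}{4y'}\,G\ge\frac{y'}{2(y+y')}\,G .$$
Since $K\le2y^{1-\delta}y'/(y+y')$, it follows that $g\le\frac43y^{1-\delta}G_{y/2}$. Each pair occurs in both orders, so Lemma \ref{lem:palm} and Jensen's inequality give
$$[g]_X\le\frac8{3\beta}\int_0^\infty y^{1-\delta}\rho(y)\log\frac{\rho(y/2)}{\rho(y)}\,dy\le\frac8{3\beta}\,\mathcal A_X\log2^{2-\delta}.$$
The same holds for $Y$. Combining this with \eqref{pd} and Lemma \ref{lem:dens}, we get for $\beta\ge2$
$$-\beta\big[G|z-w|^{1-\delta}\big]_\nu\le\frac2\pi\Big(1+\frac{8\log2}3\Big)t+O(1).$$
The constant is $1.813\ldots$, and the lemma follows from \eqref{mean}.
\end{proof}

\subsection{Vertical cuts}

\begin{lem}\label{lem:var}
If $\beta\le2$, then $\Var(\int f\,dX\mid\mathcal T)\le\E[\int f^2\,dX\mid\mathcal T]$ for every bounded real $f$ with bounded support.
\end{lem}

\begin{proof}
Consider $n\ge2$ points in a box with density proportional to $\prod|z_j-z_k|^\beta\prod W(z_j)$, where $W$ is bounded and almost everywhere positive. Let $\mathcal Sf(z)=\E[f(z_2)\mid z_1=z]$. This is a self-adjoint Markov operator on $L^2$ of the one-point marginal, and its eigenvalue $1$ is simple. We claim that $\mathcal S\le0$ on functions of mean zero. Equivalently, $\E f(z_1)f(z_2)\le(\E f(z_1))^2$ for all $f$.

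For $n=2$, the kernel $|z-w|^\beta$ is conditionally negative definite. So the form of $\mathcal S$ has only one positive direction, which is that of the constants. For $n>2$, condition on $z_3$ and use induction. This gives $(f,\mathcal Sf)\le\|\mathcal Sf\|^2$, so $\mathcal S$ has no spectrum in $(0,1)$. The claim follows, and hence $\Var\sum f(z_j)\le\E\sum f(z_j)^2$.

Apply this to the conditional law in a box $\Lambda$, and let $\Lambda$ increase to $\overline\HH$. Backward martingale convergence gives the lemma.
\end{proof}

\begin{lem}\label{lem:small}
If $\beta\le2$, then $\mathcal I(0)\le t+O(1)$.
\end{lem}

\begin{proof}
We use the representation
$$G(z,w)=2\int_0^\infty e^{-k|x-x'|}\sin ky\,\sin ky'\,\frac{dk}k .$$
The part of $\Delta_{L,0}$ coming from the left side of the strip is $-2\int_0^\infty a_kb_k\,dk/k$, where
$$a_k=\int_{0<x<L}e^{-k|x|}\sin ky\,d\nu,\qquad b_k=\int_{x<0}e^{-k|x|}\sin ky\,d\nu .$$
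With absolute values inside, the product of the $L^2$ norms of these sums is $O(\min\{k,1/k\})^{c}$ for fixed $L$ and some $c>0$, by the moment bounds for squares. So we may use Fubini's theorem, and apply Lemma \ref{lem:var} after truncation.

Condition on the tails of $X$ and $Y$. Applying Lemma \ref{lem:stat} to states conditioned on tail events shows that the conditional intensities do not depend on $x$. The conditional means of $a_k$ and $b_k$ are therefore positive multiples of the same number, and their product is nonnegative. Thus, for every $c>0$,
$$-\E\,a_kb_k\le-\E\Cov(a_k,b_k\mid\mathcal T)\le\tfrac14\E\Var(ca_k-b_k/c\mid\mathcal T).$$
Apply Lemma \ref{lem:var} to $X$ and to $Y$, and optimize in $c$. This yields
$$-\E\,a_kb_k\le\frac{\sqrt{1-e^{-2kL}}}{4k}\int_0^\infty\sin^2(ky)\,(\rho_X+\rho_Y)(y)\,dy .$$
The integral $\int_0^\infty\sqrt{1-e^{-2kL}}\,\sin^2(ky)\,k^{-2}dk$ is at most $\min\{\pi y/2,\ C\sqrt{Ly}\}$. The right side of the strip is treated in the same way, and we obtain
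$$\E\Delta_{L,0}\le\frac\pi2\int_0^Ly\,(\rho_X+\rho_Y)\,dy+O(1).$$
Hence $\mathcal I(0)\le\frac{\pi\beta}2(\mathcal A_X+\mathcal A_Y)+O(1)\le t+O(1)$, by Lemma \ref{lem:dens}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Suppose that there are two distinct wall states. Proposition \ref{prop:low} gives a pair of states with $\mathcal I(\tau)\ge(2-o(1))t$ uniformly for $|\tau|\le t^8$. This contradicts Lemma \ref{lem:big} if $\beta\ge2$, and Lemma \ref{lem:small} if $\beta\le2$. So there is at most one wall state.

Proposition \ref{prop:lim}, applied to the disk with $Q=0$, shows that one exists. Call it $\mathrm{Wall}_\beta$. For general $\calD$, $Q$ and $p$, the same proposition shows that every subsequence of $X_N$ has a further subsequence converging to $\mathrm{Wall}_\beta$, together with its correlation functions. This proves Theorem \ref{thm:1}.

Translation invariance is Lemma \ref{lem:stat}. Reflection and conditioning on a tail event both preserve the class of wall states. By uniqueness they leave $\mathrm{Wall}_\beta$ unchanged, which completes the proof of Theorem \ref{thm:2}.
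\end{proof}

\end{document}
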